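\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\DeclareMathOperator{\SL}{SL}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cB}{\mathcal{B}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Subconvexity for scattering matrices]{Subconvexity for the scattering matrix of an arbitrary hyperbolic surface with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We break the convexity bound for the Dirichlet series in the scattering matrix of any non-compact hyperbolic surface of finite area, with no arithmetic hypothesis. On the line $\Re s=3/4$ the exponent drops from $1/4$ to slightly less than $3/16$, and near $\Re s=1$ we obtain a bound of Vinogradov's shape. It follows that within bounded distance of every large height $T$ there are $\gg\log T$ resonances with $\Re s>1/10$.
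\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Gamma$ be a lattice in $\SL_2(\R)$ that contains $-1$ and has $\kappa\geq1$ cusps. The constant terms of its Eisenstein series form the $\kappa\times\kappa$ \emph{scattering matrix}, with entries
\begin{equation}\label{eq:entries}
\varphi_{\fa\fb}(s)=\sqrt{\pi}\,\frac{\Gamma(s-\frac12)}{\Gamma(s)}\,L_{\fa\fb}(s),
\qquad L_{\fa\fb}(s)=\sum_\gamma c(\gamma)^{-2s}.
\end{equation}
Here $\gamma$ runs over the geodesics from the cusp $\fa$ to the cusp $\fb$, and $2\log c(\gamma)$ is the length of $\gamma$ between two fixed horocycles. The series converges absolutely for $\Re s>1$, and the matrix is unitary for $\Re s=1/2$. Selberg's theory and the Phragm\'en--Lindel\"of principle therefore give the following \emph{convexity bound}.

\begin{theorem}\label{thm:convex}
For $1/2\leq\sigma\leq1$ and $t\geq2$ we have $L_{\fa\fb}(\sigma+it)\ll_{\Gamma,\eps}t^{1-\sigma+\eps}$.
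\end{theorem}

For the modular group, the case $\sigma=3/4$ is the convexity bound for the Riemann zeta function on its critical line. Selberg \cite{Se} discovered that the line $\sigma=3/4$ keeps a special role for every $\Gamma$. Using mean values in $t$, he showed that on average few zeros of the scattering determinant lie to its right. Kelmer \cite{Ke} extended this to higher dimensions. The subconvexity problem asks for a power saving at each individual $t$. We know of no such bound in the literature for general $\Gamma$; see Table \ref{tab}.

\begin{table}[htbp]
\centering
\caption{Results beyond convexity for scattering matrices}\label{tab}
\begin{tabular}{|c|c|c|}
\hline
 & \textbf{Congruence groups} & \textbf{All lattices}\\ \hline
\textbf{Average over $t$} & classical & \cite{Se,Ke}\\ \hline
\textbf{Individual $t$} & Weyl, Vinogradov (via \cite{Hu}) & Theorem \ref{thm:main}\\ \hline
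\end{tabular}
\end{table}

Subconvexity without Hecke operators is known for some other automorphic periods, notably from the work of Good \cite{Go} and Bernstein--Reznikov \cite{BR}. The work closest to ours in method concerns the fractal uncertainty principle. Bourgain--Dyatlov \cite{BD} used the nonlinearity of M\"obius maps to improve it, and nonlinearity is also the theme of the recent papers of Cohen--Dyatlov \cite{CD1,CD2}. Cohen--Li--Tao \cite{CLT} have bounded from below the mass of eigenfunctions and Eisenstein series in the compact part of any finite-area surface. It is possible that some saving in Theorem \ref{thm:convex} could be extracted from these methods. Our proof does not use their results.

\subsection{Resonances and examples}
Put $\varphi=\det(\varphi_{\fa\fb})$. By a \emph{resonance} we mean a pole of $\varphi$ in $\Re s<1/2$, counted with multiplicity. Thus the resonances are the points $1-\bar\rho$, where $\rho$ runs over the zeros of $\varphi$ in $\Re s>1/2$. The following examples are worth keeping in mind.
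\begin{itemize}
\item For $\SL_2(\Z)$ we have $L(s)=\zeta(2s-1)/\zeta(2s)$. The Riemann hypothesis places the non-real resonances on the line $\Re s=1/4$.
\item For a congruence subgroup, $L_{\fa\fb}$ can be expressed through Dirichlet $L$-functions \cite{Hu}.
\item For a typical noncongruence subgroup, Hecke triangle group, or point of Teichm\"uller space, no Euler product is known, and the numbers $c(\gamma)$ with their multiplicities have no evident additive structure.
\end{itemize}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be as above, let $\fa,\fb$ be cusps, and let $t\geq2$.
\begin{enumerate}[(i)]
\item With $\delta=10^{-8}$, we have
\[
L_{\fa\fb}(\tfrac34+it)\ll_\Gamma t^{3/16-\delta}.
\]
\item For $1/2\leq\sigma\leq1$, we have
\[
L_{\fa\fb}(\sigma+it)\ll_{\Gamma,\eps}t^{44(1-\sigma)^{3/2}+\eps}.
\]
\end{enumerate}
\end{theorem}

The exponent in (ii) has the same shape as in Richert's bound for the zeta function \cite{Ri}. Since both estimates hold at every height, they constrain the resonances in every bounded window.

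\begin{corollary}\label{cor:main}
There are positive constants $c_0,C_0,H_0$, depending on $\Gamma$, with the following properties.
\begin{enumerate}[(i)]
\item For all sufficiently large $T$, at least $c_0\log T$ resonances satisfy $\Re s>1/10$ and $|\Im s-T|\leq H_0$.
\item Let $0<r\leq1/4$. For all $T\geq T_0(\Gamma,r)$, at most $C_0r^{1/2}\log T$ resonances satisfy $\Re s\leq r$ and $|\Im s-T|\leq1$.
\end{enumerate}
\end{corollary}

\begin{remark}
The same deduction from Theorem \ref{thm:convex} gives (i) only with $\Re s>-\eps$, and (ii) only without the factor $r^{1/2}$. We have not optimized the constants $10^{-8}$ and $44$. We do not reach Weyl's exponent $1/6$, which is known for congruence groups.
\end{remark}

\subsection{Sketch of proof}
There are $O(N)$ geodesics with $c(\gamma)^2\asymp N$. Cutting each of them at an intermediate point turns the sum of $c(\gamma)^{-2it}$ into an average of bilinear forms
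\begin{equation}\label{eq:sketch}
\sum_{x\in X}\sum_{y\in Y}a_xb_y(x+y)^{-2it}.
\end{equation}
All that we know about $X$ and $Y$ is that they are separated at scales $1/N_1$ and $1/N_2$, where the factorization $N=N_1N_2$ is at our disposal. The convexity bound is the trivial bound for \eqref{eq:sketch} at $N=t$. For the linear phase $txy$ that bound would be attained by arithmetic progressions, so we have to use the curvature of the logarithm.

For part (ii) we take $N_1=N_2$ and follow the bilinear method of Vinogradov and Korobov \cite[\S8.5]{IK}. That method ordinarily relies on the variables being integers. We replace Vinogradov's mean value theorem by a version for arbitrary separated sets, with a different tolerance in each degree. It is proved by applying the decoupling theorem of Bourgain--Demeter--Guth \cite{BDG} in successively lower dimensions.

For part (i) we take $N_1$ small and bound the fourth moment, in $y$, of the sum over $x$. The short sum acts like an amplifier: lengthening it increases the saving until the off-diagonal terms take over. This happens at $N_1=t^{1/4}$ and gives the exponent $3/16$, as in Bykovskii's work \cite{By} on arithmetic $L$-functions. To go further, we evaluate the off-diagonal terms by stationary phase. After a square-root substitution they take the form \eqref{eq:sketch} again, with $t$ doubled. The estimate behind part (ii) then gives cancellation among them.

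\subsection{Organization of the paper}
Notation is fixed in \S\ref{sec:notation}, and \S\ref{sec:reduction} carries out the reduction to bilinear forms. These are estimated in \S\ref{sec:short} and \S\ref{sec:fourth}. In \S\ref{sec:proof} we deduce Theorem \ref{thm:main} and Corollary \ref{cor:main}. The mean value theorem, Proposition \ref{prop:mean}, is proved in the Appendix.

\section{Basic notations}\label{sec:notation}

\subsection{Global}\label{sec:global}
Let $G=\SL_2(\R)$, with a fixed Haar measure, and let $U$ be the group of upper-triangular unipotent matrices with integer entries. For each cusp $\fa$, fix $\sigma_\fa\in G$ such that $\sigma_\fa\infty=\fa$ and the stabilizer of $\fa$ in $\Gamma$ is $\pm\sigma_\fa U\sigma_\fa^{-1}$. Write $c(g)$ for the lower-left entry of $g\in G$. The sum in \eqref{eq:entries} is over
\begin{equation}\label{eq:cosets}
\gamma\in U\backslash\sigma_\fa^{-1}\Gamma\sigma_\fb/U\quad\text{with }c(\gamma)>0.
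\end{equation}
We use the following standard facts; see \cite[Chapters 3 and 6]{Iw} and \cite[Chapters 6 and 8]{He}.
\begin{itemize}
\item The series $L_{\fa\fb}(s)$ converges absolutely for $\Re s>1$.
\item The function $\varphi_{\fa\fb}$ is meromorphic. In $\Re s\geq1/2$ it has only finitely many poles, all in $(1/2,1]$. It is bounded for $1/2\leq\Re s\leq3/2$, $|\Im s|\geq1$.
\item We have $\varphi(s)\varphi(1-s)=1$, and $|\varphi(s)|=1$ for $\Re s=1/2$.
\end{itemize}
By Stirling's formula, away from the poles we have
\begin{equation}\label{eq:apriori}
L_{\fa\fb}(s)\ll|s|^{1/2}\qquad(1/2\leq\Re s\leq3).
\end{equation}
Implied constants may depend on $\Gamma$ and $\eps$ throughout.

\subsection{Local}
We write $e(x)=e^{2\pi ix}$. A set of real numbers is \emph{$d$-separated} if its distinct elements differ by at least $d$.

\begin{definition}
For $N_1,N_2\geq1$ and $t\in\R$, let $\cB(N_1,N_2;t)$ be the supremum of
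\[
\Big|\sum_{x\in X}\sum_{y\in Y}a_xb_y(x+y)^{it}\Big|
\]
over all $1/N_1$-separated sets $X\subset[1,2]$, all $1/N_2$-separated sets $Y\subset[1,2]$, and all complex numbers with $|a_x|,|b_y|\leq1$.
\end{definition}

This quantity is even in $t$, and trivially $\cB(N_1,N_2;t)\leq4N_1N_2$.

\section{Reduction to bilinear forms}\label{sec:reduction}

\subsection{Cusps as vectors}
For column vectors $v,w\in\R^2$, let $[v,w]$ be the matrix with columns $v,w$. Put $e_1=(1,0)^{\mathsf T}$ and $V_\fa=\Gamma\sigma_\fa e_1$.

\begin{lemma}\label{lem:vectors}
\leavevmode
\begin{enumerate}[(i)]
\item If $v,v'\in V_\fa$ and $v'\neq\pm v$, then $|\det[v,v']|\geq1$.
\item The group $\Gamma$ acts freely on the pairs $(v,w)\in V_\fa\times V_\fb$ with $\det[v,w]>0$. The orbits correspond bijectively to the double cosets \eqref{eq:cosets}, with $c(\gamma)=\det[v,w]$.
\end{enumerate}
\end{lemma}
\begin{proof}
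For $g,h\in G$ we have $\det[ge_1,he_1]=c(g^{-1}h)$. An element of $\sigma_\fa^{-1}\Gamma\sigma_\fa$ with $c=0$ lies in $\pm U$. By Shimizu's lemma, every other element of this discrete group has $|c|\geq1$. This gives (i). For (ii), note that the stabilizer of $\sigma_\fa e_1$ in $\Gamma$ is $\sigma_\fa U\sigma_\fa^{-1}$, and that only the identity fixes two independent vectors.
\end{proof}

\subsection{Unfolding}

\begin{proposition}\label{prop:reduction}
Let $W$ range over a bounded family of smooth functions supported in $[1/2,2]$. For $N_1,N_2\geq1$, $N=N_1N_2$ and $t\in\R$, we have
\[
\sum_\gamma c(\gamma)^{-2it}\,W\!\left(\frac{c(\gamma)^2}{N}\right)\ll\cB(N_1,N_2;2t).
\]
\end{proposition}
\begin{proof}
Fix $\omega\in C_c^\infty(G)$ of integral $1$, supported on matrices $[v,w]$ with
\begin{equation}\label{eq:sector}
v=v_1(1,-x)^{\mathsf T},\quad w=w_1(1,y)^{\mathsf T},\qquad v_1,w_1>0,\quad x,y\in[1,2].
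\end{equation}
Define $F(v,w)=\omega([v,w/d])W(d^2)$ if $d=\det[v,w]>0$, and $F(v,w)=0$ otherwise. Then $F$ lies in a bounded subset of $C_c^\infty(\R^4)$. It is supported in $\Omega_1\times\Omega_2$ for fixed compact sets $\Omega_1,\Omega_2$ of vectors of the form \eqref{eq:sector}.

If $\det[v,w]=c>0$, then $h=[v/\sqrt{N_1},\sqrt{N_1}\,w/c]$ lies in $G$, and
\[
\int_GF\left(\frac{g^{-1}v}{\sqrt{N_1}},\frac{g^{-1}w}{\sqrt{N_2}}\right)dg
=W(c^2/N)\int_G\omega(g^{-1}h)\,dg=W(c^2/N).
\]
By Lemma \ref{lem:vectors}(ii), the sum in the proposition therefore equals
\[
\int_{\Gamma\backslash G}\ \sum_{v\in g^{-1}V_\fa}\ \sum_{w\in g^{-1}V_\fb}
F\left(\frac v{\sqrt{N_1}},\frac w{\sqrt{N_2}}\right)\det[v,w]^{-2it}\,dg.
\]
Fix $g$, and restrict the sums to $v\in\sqrt{N_1}\,\Omega_1$ and $w\in\sqrt{N_2}\,\Omega_2$. In the coordinates \eqref{eq:sector} we have $\det[v,w]=v_1w_1(x+y)$. For distinct $v,v'$, Lemma \ref{lem:vectors}(i) gives
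\[
|x-x'|=\frac{|\det[v,v']|}{v_1v_1'}\gg\frac1{N_1}.
\]
So the points $x$ can be split into $O(1)$ sets that are $1/N_1$-separated, and similarly for $y$. Fourier inversion separates the variables in $F$ at the cost $\|\widehat F\|_1\ll1$. The integrand is thus $O(\cB(N_1,N_2;2t))$, uniformly in $g$. As $\Gamma\backslash G$ has finite volume, the claim follows.
\end{proof}

\section{Short bilinear forms}\label{sec:short}

\subsection{Main statement}

\begin{proposition}\label{prop:short}
Let $N>1$ and $t=N^\lambda$, with $1\leq\lambda\leq\lambda_0$. Then
\[
\cB(N,N;t)\ll_{\lambda_0}N^{2-1/(1600\lambda^2)}.
\]
\end{proposition}

\subsection{Preliminaries}
The first ingredient is the mean value theorem proved in the Appendix.

\begin{proposition}\label{prop:mean}
Let $M\geq1$, let $\Xi\subset[0,1)$ be $1/M$-separated, and let $R_1\geq\dots\geq R_K\geq1$. Put $p=K(K+1)/2$. The number of tuples $(\xi_1,\dots,\xi_{2p})\in\Xi^{2p}$ with
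\[
\Big|\sum_{i=1}^p(\xi_i^j-\xi_{p+i}^j)\Big|\leq\frac1{R_j}\qquad(1\leq j\leq K)
\]
is $\ll_{K,\eps}M^{2p+\eps}\prod_{j=1}^K\min(R_j,M^j)^{-1}$.
\end{proposition}

The second is the double large sieve of Bombieri--Iwaniec \cite[Lemma 2.4]{BI}.

\begin{lemma}\label{lem:sieve}
Let $\mathcal U,\mathcal V$ be finite families of points of $\R^K$, with repetitions allowed. Suppose that $|u_j|\leq U_j$ for $u\in\mathcal U$ and $|v_j|\leq V_j$ for $v\in\mathcal V$. If $|a_u|,|b_v|\leq1$, then
\[
\Big|\sum_{u\in\mathcal U}\sum_{v\in\mathcal V}a_ub_ve(u\cdot v)\Big|^2\ll_K J_{\mathcal U}J_{\mathcal V}\prod_{j=1}^K(1+U_jV_j).
\]
Here $J_{\mathcal U}$ counts the pairs $u,u'$ with $|u_j-u_j'|\leq1/V_j$ for all $j$, and $J_{\mathcal V}$ counts the pairs $v,v'$ with $|v_j-v_j'|\leq1/U_j$ for all $j$.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:short}}
Set
\[
m=\lceil\lambda\rceil,\quad K=4m,\quad Q=t^{1/K},\quad H=Q^{1/2},\quad M=N/H,\quad R_j=Q^{K-j}.
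\]
Since $\lambda\leq m\leq2\lambda$, we have $N^{1/8}\leq Q\leq N^{1/4}$, and hence $Q^3\leq M\leq Q^8$.

Cut $[1,2]$ into $O(H)$ intervals of length at most $1/H$. Consider the terms with $x=x_0+x'$ and $y=y_0+y'$, where $x_0,y_0$ are left endpoints and $0\leq x',y'\leq1/H$. With $z=x_0+y_0$, we have
\[
x+y=\frac{(z+x')(z+y')}{z}\left(1-\frac{\xi\eta}Q\right),\qquad
\xi=\frac{Hx'}{z+x'},\quad\eta=\frac{Hy'}{z+y'}.
\]
The first factor can be absorbed into the coefficients. The points $\xi$ lie in $[0,1/2]$ and are $1/(8M)$-separated, so they form at most eight $1/M$-separated sets. The same holds for the points $\eta$. Moreover,
\[
t\log\left(1-\frac{\xi\eta}Q\right)=-\sum_{j=1}^K\frac{R_j}{j}\,\xi^j\eta^j+O(1/Q).
\]
It follows that
\begin{equation}\label{eq:localize}
\cB(N,N;t)\ll\frac{N^2}Q+H^2\sup|S|,\qquad
S=\sum_\xi\sum_\eta a_\xi b_\eta\,e\Big(-\sum_{j=1}^K\frac{R_j}{2\pi j}\,\xi^j\eta^j\Big).
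\end{equation}
In the supremum, $\xi$ and $\eta$ run over $1/M$-separated subsets of $[0,1)$, and $|a_\xi|,|b_\eta|\leq1$.

Let $p=K(K+1)/2$. Apply H\"older's inequality with exponent $p$ to the sum over $\eta$, and expand the $p$th power of the inner sum. Then do the same to the resulting sum over $(\xi_1,\dots,\xi_p)$. This gives
\[
|S|^{p^2}\ll M^{2p(p-1)}|S'|,\qquad S'=\sum_u\sum_va'_ub'_v\,e(u\cdot v),
\]
where $|a'_u|,|b'_v|\leq1$, and $u,v$ are indexed by $p$-tuples:
\[
u_j=\sum_{i=1}^p\xi_i^j,\qquad v_j=-\frac{R_j}{2\pi j}\sum_{i=1}^p\eta_i^j.
\]
We use Lemma \ref{lem:sieve} with $U_j=2\pi p$ and $V_j=pR_j$. Since $j\leq p$, both $J_{\mathcal U}$ and $J_{\mathcal V}$ are bounded by Proposition \ref{prop:mean}. Now $\min(R_j,M^j)\geq Q^{\min(K-j,3j)}$, and
\[
\sum_{j=1}^K\min(K-j,3j)=6m^2,\qquad\sum_{j=1}^K(K-j)=8m^2-2m.
\]
Therefore
\[
|S'|^2\ll M^{4p+\eps}Q^{8m^2-2m-12m^2}\ll M^{4p}Q^{-4m^2}.
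\]
As $p=2m(4m+1)\leq10m^2$, we conclude that
\[
|S|\ll M^2Q^{-2m^2/p^2}\leq M^2Q^{-1/(50m^2)}\leq M^2N^{-1/(1600\lambda^2)}.
\]
Inserting this in \eqref{eq:localize} completes the proof.\qed

\section{A fourth moment estimate}\label{sec:fourth}

\subsection{Main statement}
Put $\delta_0=1/(2\cdot10^6)$.

\begin{proposition}\label{prop:fourth}
Let $t\geq2$ and $N=t^{(1+\delta_0)/4}$. Let $X\subset[1,2]$ be $1/N$-separated, let $|a_x|\leq1$, and put $A(y)=\sum_{x\in X}a_x(x+y)^{it}$. Then
\[
\int_1^2|A(y)|^4\,dy\ll N^2\log t.
\]
\end{proposition}

We may assume that $t$ is large. Fix a smooth function $w\geq0$ that is supported in $[1/2,3]$ and equals $1$ on $[1,2]$. Then
\begin{equation}\label{eq:expand}
\int|A|^4w=\sum_{\mathbf x\in X^4}a_{x_1}a_{x_2}\overline{a_{x_3}a_{x_4}}\,I(\mathbf x),\qquad
I(\mathbf x)=\int e^{it\phi(y)}w(y)\,dy,
\end{equation}
where
\[
\phi=\log\frac{P_{12}}{P_{34}},\qquad P_{ij}(y)=(y+x_i)(y+x_j).
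\]
Let $E=\lceil t^{\delta_0}\rceil$, and cut $[1,2]$ into $E$ equal intervals. A \emph{cell} is a product of four of these. It is \emph{generic} if no two of the four are equal or adjacent, and \emph{degenerate} otherwise.

\subsection{The phase}
Write $P_{12}-P_{34}=\alpha y+\beta$, so that $\alpha=x_1+x_2-x_3-x_4$, and put $\Delta=|\alpha|+|\beta|$. Evaluation at $y=-x_3$ gives
\begin{equation}\label{eq:Delta}
|(x_1-x_3)(x_2-x_3)|\leq2\Delta.
\end{equation}

\begin{lemma}\label{lem:phase}
For $y\in[1/4,4]$ we have $\phi^{(k)}\ll_k\Delta$ and $|\phi'|+|\phi''|\gg\Delta$. If $t\Delta\geq1$, then
\begin{equation}\label{eq:stationary}
I(\mathbf x)=\sum_{\phi'(y_0)=0}e^{\pm i\pi/4}\left(\frac{2\pi}{t|\phi''(y_0)|}\right)^{1/2}w(y_0)e^{it\phi(y_0)}+O\left(\frac1{t\Delta}\right),
\end{equation}
where $\pm$ is the sign of $\phi''(y_0)$. In all cases $I(\mathbf x)\ll(1+t\Delta)^{-1/2}$.
\end{lemma}
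\begin{proof}
The upper bounds hold because $e^\phi=1+(\alpha y+\beta)/P_{34}\asymp1$. Next, $\phi'=n/(P_{12}P_{34})$, where
\[
n=\alpha P_{34}-(\alpha y+\beta)P_{34}',\qquad n'=-2(\alpha y+\beta).
\]
Hence $|\phi'|+|\phi''|\gg|n|+|n'|\gg|\alpha|+|\alpha y+\beta|\gg\Delta$. So for $\Delta>0$ the functions $\phi/\Delta$ form a bounded family in $C^\infty$, with $O(1)$ critical points, all uniformly nondegenerate. Stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho} now gives \eqref{eq:stationary}, and the last assertion follows.
\end{proof}

\subsection{Degenerate cells}

\begin{lemma}\label{lem:degenerate}
The degenerate cells contribute $O\big((N^2+N^4t^{-1/2}E^{-1/2})\log t\big)$ to \eqref{eq:expand}.
\end{lemma}
\begin{proof}
We first count the quadruples with $\Delta\leq D$. There are $O(N)$ choices for $x_3$. By \eqref{eq:Delta} and the separation of $X$, there are then $O(N+DN^2\log t)$ choices for $(x_1,x_2)$. Since $|\alpha|\leq D$, there remain $O(1+DN)$ choices for $x_4$. The total is $O((N^2+D^2N^4)\log t)$.

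We use the trivial bound for $\Delta\leq1/t$, and Lemma \ref{lem:phase} in dyadic ranges above that. The sum of $|I(\mathbf x)|$ over all quadruples with $\Delta\leq1/E$ is then
\[
\ll(N^2+N^4t^{-1/2}E^{-3/2})\log t.
\]
The degenerate cells contain $O(N^4/E)$ quadruples. Those with $\Delta>1/E$ contribute $O(E^{1/2}t^{-1/2})$ each.
\end{proof}

\subsection{Generic cells}

\begin{lemma}\label{lem:generic}
The generic cells contribute $O(N^4t^{-1/2}E^{-1})$ to \eqref{eq:expand}.
\end{lemma}
\begin{proof}
On a generic cell the $x_i$ occur in a fixed order and are at least $1/E$ apart. By \eqref{eq:Delta} we have $\Delta\gg E^{-2}$. The error terms in \eqref{eq:stationary} therefore total $O(N^4E^2/t)$, which is acceptable.

We may swap $x_1$ with $x_2$, or $x_3$ with $x_4$. We may also swap the two pairs, which conjugates the summand. So we can assume that $x_3$ is the smallest point and that $x_1<x_2$. If $x_4<x_2$, then
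\[
\phi'(y)=\Big(\frac1{y+x_1}-\frac1{y+x_3}\Big)+\Big(\frac1{y+x_2}-\frac1{y+x_4}\Big)<0
\]
for $y>0$, and \eqref{eq:stationary} has no main term. This leaves the order $x_3<x_1<x_2<x_4$.

Fix $x_3$ and $x_4$. For $i=1,2$ put
\[
z=\frac{y+x_3}{y+x_4},\qquad\theta_i=\frac{x_4-x_i}{x_4-x_3},\qquad u_i=\Big(\frac{x_i-x_3}{x_4-x_i}\Big)^{1/2}.
\]
Then $(y+x_i)/(y+x_4)=\theta_i(z+u_i^2)$, whence
\[
e^{\phi(y)}=\theta_1\theta_2\Big(z+\frac{u_1^2u_2^2}z+u_1^2+u_2^2\Big).
\]
For $y>0$ we have $z>0$ and $dz/dy>0$. So there is at most one critical point $y_0>0$. It is a minimum, it occurs at $z=u_1u_2$, and
\begin{equation}\label{eq:critical}
e^{it\phi(y_0)}=\theta_1^{it}\,\theta_2^{it}\,(u_1+u_2)^{2it}.
\end{equation}

Define $b(x_1,x_2)=w(y_0)\phi''(y_0)^{-1/2}$, with $b=0$ if there is no critical point. Lemma \ref{lem:phase} and the implicit function theorem give $\partial y_0/\partial x_i\ll1/\Delta$ on the support of $b$. Hence
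\[
b\ll\Delta^{-1/2}\ll E,\qquad\nabla b\ll\Delta^{-3/2}\ll E^3.
\]
Cut the ranges of $x_1$ and $x_2$ further, into intervals of length $E^{-4}$, and replace $b$ by a constant on each resulting square. The total error, summed over all quadruples, is $O(N^4t^{-1/2}E^{-1})$.

On these squares we have
\[
E^{-1/2}\leq u_i\leq E^{1/2},\qquad\tfrac12E^{-1/2}\leq\frac{du_i}{dx_i}\leq E^{5/2}.
\]
Fix a square, let $u_i^0$ be the minimum of $u_i$ on it, and put
\[
\ell=\frac{u_1^0+u_2^0}2,\qquad\tilde u_i=1+\frac{u_i-u_i^0}{\ell}.
\]
Then $\tilde u_i\in[1,2]$ and $u_1+u_2=\ell(\tilde u_1+\tilde u_2)$. The values of $\tilde u_i$ for $x_i\in X$ are $1/(2EN)$-separated. By \eqref{eq:critical}, the sum over the square is therefore
\[
\ll Et^{-1/2}\,\cB(2EN,2EN;2t).
\]
We have $2t=(2EN)^\lambda$ with $1\leq\lambda\leq4$, so Proposition \ref{prop:short} gives
\[
\cB(2EN,2EN;2t)\ll E^2N^2t^{-1/102400}.
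\]
There are $O(N^2)$ pairs $(x_3,x_4)$, and at most $E^8$ squares for each pair. The total is $O(N^4t^{-1/2}E^{11}t^{-1/102400})$. This is acceptable because $12\delta_0<1/102400$.
\end{proof}

Since $N^2t^{-1/2}E^{-1/2}\leq1$, Proposition \ref{prop:fourth} follows from Lemmas \ref{lem:degenerate} and \ref{lem:generic}.

\subsection{Application to bilinear forms}

\begin{corollary}\label{cor:long}
Let $t\geq2$, $N_1=t^{(1+\delta_0)/4}$ and $1\leq N_2\leq t$. Then
\[
\cB(N_1,N_2;t)\ll(N_1N_2)^{3/4}\,t^{(3-\delta_0)/16}\log t.
\]
\end{corollary}
\begin{proof}
Let $A$ be as in Proposition \ref{prop:fourth}, with $N=N_1$. We have
\[
A'(y)=it\int_0^\infty e^{-u(y+1)}\sum_xa_xe^{-u(x-1)}(x+y)^{it}\,du.
\]
So the proposition and Minkowski's inequality give $\int_1^2|A'|^4\ll t^4N_1^2\log t$. For each $y\in Y$, choose an interval $J_y\subset[1,2]$ of length $1/t$ that contains $y$. Then
\[
|A(y)|^4\ll t\int_{J_y}|A|^4+t^{-3}\int_{J_y}|A'|^4.
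\]
As $N_2\leq t$, these intervals have bounded overlap. Thus $\sum_{y\in Y}|A(y)|^4\ll tN_1^2\log t$. By H\"older's inequality,
\[
\sum_{y\in Y}|A(y)|\ll N_2^{3/4}(tN_1^2)^{1/4}\log t=(N_1N_2)^{3/4}(t/N_1)^{1/4}\log t.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Truncation}
Throughout this subsection and the next, $t\geq2$ and $\tau=2t$.

\begin{lemma}\label{lem:truncate}
For $3/4\leq\sigma\leq1$ and $1\leq N_0\leq\tau^2$, we have
\[
L_{\fa\fb}(\sigma+it)\ll1+N_0^{1/2-\sigma}t^{1/2}
+(\log t)\sup_{1\leq N\leq N_0}N^{-\sigma}\inf_{\substack{N_1N_2=N\\N_1,N_2\geq1}}\cB(N_1,N_2;\tau).
\]
\end{lemma}
\begin{proof}
Fix a smooth function $V$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Its Mellin transform $\widetilde V$ has a simple pole of residue $1$ at $0$, has no other poles, and decays rapidly in vertical strips. With $s=\sigma+it$,
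\[
\sum_\gamma c(\gamma)^{-2s}\,V\!\left(\frac{c(\gamma)^2}{N_0}\right)
=\frac1{2\pi i}\int_{(2)}L_{\fa\fb}(s+z)\widetilde V(z)N_0^z\,dz.
\]
Move the contour to $\Re z=1/2-\sigma$. The pole at $z=0$ contributes $L_{\fa\fb}(s)$. The other poles have $\Im z=-t$ and contribute $O(1)$. By \eqref{eq:apriori}, the remaining integral is $O(N_0^{1/2-\sigma}t^{1/2})$.

Split the left side dyadically, with $N=2^{-j}N_0$. The pieces with $N<1$ involve only finitely many $\gamma$ and contribute $O(1)$. To the others, apply Proposition \ref{prop:reduction} with $W(u)=u^{-\sigma}(V(u)-V(2u))$.
\end{proof}

\subsection{Finishing the proof}
For part (i), take $\sigma=3/4$ and
\[
N_1=\tau^{(1+\delta_0)/4},\qquad N_0=\tau N_1.
\]
Then $N_0^{-1/4}t^{1/2}\ll t^{(3-\delta_0)/16}$. For $N<N_1$, the trivial bound gives $N^{-3/4}\cB\ll N_1^{1/4}\ll t^{1/8}$. For $N_1\leq N\leq N_0$, apply Corollary \ref{cor:long} with $N_2=N/N_1$. Lemma \ref{lem:truncate} yields
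\[
L_{\fa\fb}(\tfrac34+it)\ll t^{3/16-\delta_0/16}(\log t)^2.
\]
This proves (i), since $\delta_0/16>10^{-8}$.

For $\sigma\leq3/4$, part (ii) follows from \eqref{eq:apriori}. For $\sigma\geq3/4$ take $N_0=\tau^2$, so that $N_0^{1/2-\sigma}t^{1/2}\leq1$. Write $N=\tau^\nu$. If $\nu\leq\eps$, the trivial bound suffices. If $\eps<\nu\leq2$, then Proposition \ref{prop:short} with $\lambda=2/\nu$ gives
\[
N^{-\sigma}\cB(\sqrt N,\sqrt N;\tau)\ll\tau^{\nu(1-\sigma)-\nu^3/12800}.
\]
The maximum of the exponent over $\nu\geq0$ is
\[
\tfrac23(12800/3)^{1/2}(1-\sigma)^{3/2}\leq44(1-\sigma)^{3/2}.
\]
This proves (ii).\qed

\subsection{Proof of Corollary \ref{cor:main}}
The determinant of $(L_{\fa\fb}(s))$ is a nonzero Dirichlet series $\sum_nd_nb_n^{-s}$, with $0<b_1<b_2<\cdots$ and $d_1\neq0$. It converges absolutely for $\Re s>1$, and its first term dominates when $\Re s$ is large. Let $s_j$ be the poles of $\varphi$ in $(1/2,1]$, listed with multiplicity, and put
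\[
f(s)=b_1^{s-1/2}\varphi(s)\prod_j\frac{s-s_j}{s-1+s_j}.
\]
By \S\ref{sec:global}, the function $f$ is holomorphic and bounded on $\Re s\geq1/2$, and has modulus $1$ on the boundary. Its zeros $\rho$ there are those of $\varphi$, and their real parts are bounded. For every sufficiently large fixed $A$ we have
\begin{equation}\label{eq:right}
|f(A+iT)|\asymp_A(2+|T|)^{-\kappa/2}\qquad(T\in\R).
\end{equation}

For $1/2\leq\sigma\leq1$ and $\Re\rho>\sigma$, the Green function of the half-plane $\Re s>\sigma$ with pole $A+iT$ is
\begin{equation}\label{eq:green}
g_\sigma(\rho)=\log\left|\frac{A+iT+\bar\rho-2\sigma}{A+iT-\rho}\right|
=\big(1+O(1/A)\big)(\Re\rho-\sigma)\,k_T(\rho),
\end{equation}
where $k_T(\rho)=2A/(A^2+(T-\Im\rho)^2)$. An inner function that is analytic across the boundary line is a Blaschke product times an exponential \cite[Chapter II]{Ga}. So \eqref{eq:right} gives
\begin{equation}\label{eq:allzeros}
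\sum_\rho g_{1/2}(\rho)=\frac\kappa2\log(2+|T|)+O_A(1).
\end{equation}
In particular,
\begin{equation}\label{eq:unit}
\sum_{|\Im\rho-u|\leq1}(\Re\rho-\tfrac12)\ll\log(2+|u|)\qquad(u\in\R).
\end{equation}

Suppose that $L_{\fa\fb}(\sigma+it)\ll t^\theta$ for all $\fa,\fb$ and all $t\geq2$. Then $f(s)s^{\kappa(1/2-\theta)}$ is bounded on the line $\Re s=\sigma$, and by Phragm\'en--Lindel\"of also to its right. Dividing it by the Blaschke factors of this half-plane and using \eqref{eq:right}, we find that
\begin{equation}\label{eq:jensen}
\sum_{\Re\rho>\sigma}g_\sigma(\rho)\leq\kappa\theta\log T+O_{A,\sigma,\theta}(1)\qquad(T\geq2).
\end{equation}

To prove (i), take $\sigma=3/4$ and $\theta=3/16-\delta$. If $\Re\rho\geq9/10$, then $\Re\rho-\frac12\leq\frac83(\Re\rho-\frac34)$. Combining \eqref{eq:green}, \eqref{eq:allzeros} and \eqref{eq:jensen}, we obtain
\[
\sum_{\Re\rho<9/10}(\Re\rho-\tfrac12)\,k_T(\rho)\geq\Big(\frac{8\delta}3-O(1/A)\Big)\kappa\log T-O_A(1).
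\]
Fix $A$ so large that the right side exceeds $2\delta\log T$ for large $T$. By \eqref{eq:unit}, for $T\geq H_0$ the zeros with $|\Im\rho-T|>H_0$ contribute $O(AH_0^{-1}\log T)$. This is less than $\delta\log T$ if $H_0$ is large enough. Each remaining zero contributes $O(1)$, so there are $\gg\log T$ of them. The corresponding resonances $1-\bar\rho$ have real part greater than $1/10$.

To prove (ii), take $\sigma=1-2r$ and $\theta=45(2r)^{3/2}$. A zero with $\Re\rho\geq1-r$ and $|\Im\rho-T|\leq1$ has $g_\sigma(\rho)\gg r$. By \eqref{eq:jensen}, the number of such zeros is $O(r^{1/2}\log T)+O_r(1)$.\qed

\appendix
\section{Proof of Proposition \ref{prop:mean}}

We use the decoupling theorem of \cite{BDG} in terms of Fourier supports; for this formulation see also \cite{GLYZ}.

\begin{theorem}\label{thm:decoupling}
Let $k\geq1$ and $q=k(k+1)$. Let $J$ run over the dyadic subintervals of $[0,1)$ of length $d$. Suppose that $f_J$ is a Schwartz function on $\R^k$ whose Fourier transform is supported in
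\[
\{(\xi,\xi^2,\dots,\xi^k):\xi\in J\}+[-d^k,d^k]^k.
\]
Then
\[
\Big\|\sum_Jf_J\Big\|_q\ll_{k,\eps}d^{-\eps}\Big(\sum_J\|f_J\|_q^2\Big)^{1/2}.
\]
\end{theorem}

By Minkowski's inequality, the same estimate holds for functions on $\R^K$ that satisfy the hypothesis in the first $k$ variables whenever the other variables are fixed.

\begin{proof}[Proof of Proposition \ref{prop:mean}]
Fix a Schwartz function $\psi_0$ whose Fourier transform is even, supported in $[-1,1]$, positive on $(-1,1)$, and of integral $1$. Then $\psi_0$ is real and $|\psi_0|\leq1$. Put $\psi(u)=\prod_{j=1}^K\psi_0(u_j/R_j)$. For a dyadic interval $I\subset[0,1)$ with $|I|\geq1/M$, define
\[
g_I(u)=\frac{\psi(u)}{2M|I|}\sum_{\xi\in\Xi\cap I}e(u_1\xi+\dots+u_K\xi^K).
\]
Since $\Xi$ is $1/M$-separated, we have $|g_I|\leq|\psi|\leq1$.

The Fourier transform of $\psi_0^{2p}$ is nonnegative, and it is $\gg1$ on $[-1,1]$. Hence the number of tuples to be counted is
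\begin{equation}\label{eq:count}
\ll\frac{M^{2p}}{R_1\cdots R_K}\int_{\R^K}|g_{[0,1)}|^{2p}.
\end{equation}

For $1\leq k\leq K$, let $d_k$ be the least integer power of $2$ with $d_k\geq\max(R_k^{-1/k},M^{-1})$. Put $d_{K+1}=1$. Then
\[
d_1\leq d_2\leq\dots\leq d_{K+1},\qquad d_k^k\asymp\min(R_k,M^k)^{-1}.
\]
Set
\[
\mathcal I_0=\int\psi^2\ll R_1\cdots R_K,\qquad
\mathcal I_k=\max_{|I|=d_{k+1}}\int|g_I|^{k(k+1)}\quad(1\leq k\leq K).
\]
The integral in \eqref{eq:count} is $\mathcal I_K$.

Let $|I|=d_{k+1}$. Then $g_I$ is the average of $g_J$ over the $d_{k+1}/d_k$ dyadic subintervals $J\subset I$ of length $d_k$. For $j\leq k$ we have $1/R_j\leq1/R_k\leq d_k^k$. So Theorem \ref{thm:decoupling} applies in the first $k$ variables, and gives
\[
\int|g_I|^{k(k+1)}\ll M^\eps\Big(\frac{d_k}{d_{k+1}}\Big)^{k(k+1)/2}\max_J\int|g_J|^{k(k+1)}.
\]
Because $|g_J|\leq|\psi|\leq1$, the last integral is at most $\mathcal I_{k-1}$. Iterating from $k=K$ down to $k=1$, we obtain
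\[
\mathcal I_K\ll M^{K\eps}\,\mathcal I_0\prod_{k=1}^K\Big(\frac{d_k}{d_{k+1}}\Big)^{k(k+1)/2}
=M^{K\eps}\,\mathcal I_0\prod_{k=1}^Kd_k^k.
\]
Together with \eqref{eq:count}, this proves the proposition.
\end{proof}

\end{document}
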